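\documentclass[letterpaper,11pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm,times}
\usepackage[margin=1in]{geometry}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}{Observation}
\newenvironment{proofof}[1]{\begin{proof}[Proof of #1]}{\end{proof}}

\newcommand{\vbp}{\text{\sc vbp}}
\newcommand{\opt}{\text{\sc Opt}}
\newcommand{\E}{\mathbb{E}}

\title{Tight Asymptotic Bounds for Online Vector Bin Packing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In online vector bin packing, vectors from $[0,1]^d$ arrive one at a time and have to be placed in as few unit bins as possible. Bansal and Cohen~\cite{BC20} proved that every randomized algorithm has asymptotic competitive ratio $\Omega(d/\log^3 d)$, and Balogh et al.~\cite{BCEL} raised this to $\Omega(d/\log^2 d)$. First-Fit achieves $d+0.7$, so the order of growth remained open. We show that it is linear: every randomized algorithm has ratio at least $d/4$, even when an arbitrary additive term $q(d)$ is allowed. For deterministic algorithms we also find the leading constant, by proving that the optimal asymptotic ratio lies between $(d+1)/2$ and $d/2+O(\sqrt d)$. Finally, if all entries are at most $1/B$ for an integer $B$, we show that the optimal ratio is $\Theta(d^{1/B})$, with universal constants.
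\end{abstract}

\section{Introduction}
An instance of $d$-dimensional vector bin packing ($\vbp$) is a list $W$ of items, each a vector in $[0,1]^d$. A set of items \emph{fits} in a bin if its sum is at most $1$ in every coordinate. The task is to split $W$ into as few such sets as possible, and we write $\opt(W)$ for the minimum. For $d=1$ this is ordinary bin packing. For larger $d$ it models the placement of jobs on identical machines when every job needs several resources at once.

We study the online problem, in which each item has to be placed for good before the next one is seen. Let $A(W)$ be the number of bins that an algorithm $A$ uses on $W$. The best upper bound we know of dates from 1976, when Garey et al.~\cite{GGJY76} proved that First-Fit has competitive ratio $d+0.7$. In the other direction, Azar et al.~\cite{ACKS13} derived an $\Omega(d/\log^2 d)$ lower bound for randomized algorithms from the online coloring lower bound of Halld\'orsson and Szegedy~\cite{HS94}. For deterministic algorithms, the same reduction turns a recent coloring result of Kawarabayashi, Yoneda and Yoneda~\cite{KYY26} into a lower bound of $\Omega(d/\log d)$.

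Azar et al.\ also considered instances whose entries are all at most $1/B$, for an integer $B$. We call these instances \emph{$B$-small}. For $B\ge 2$ they proved a lower bound of $\Omega(d^{1/B-\epsilon})$ and an upper bound of $d^{1/(B-1)}$ times a polylogarithmic factor. Li and Pankratov~\cite{LP23} sharpened the lower bound to $\Omega(d^{1/B})$.

\paragraph{Asymptotic guarantees.}
Each of these lower bounds uses instances whose size is bounded in terms of $d$, so it disappears once the algorithm is granted an additive term depending on $d$. Such a term is customary in bin packing, where $d$ is usually fixed and $\opt$ is large. Bansal and Cohen~\cite{BC20} showed that a lower bound of $\Omega(d/\log^3 d)$ survives every additive term. Balogh, Epstein and Levin~\cite{BEL20} obtained $\Omega(d/\log^2 d)$ in this asymptotic sense, and the paper of Balogh, Cohen, Epstein and Levin~\cite{BCEL} proves that bound for randomized algorithms too. To our knowledge it is the best asymptotic lower bound for large $d$, even for deterministic algorithms.

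The logarithms come from online coloring, and there they cannot be avoided: randomized algorithms color $n$-vertex graphs with ratio $O(n(\log\log n)^2/\log^2 n)$~\cite{KYY26}. One could therefore hope for an $o(d)$-competitive algorithm for $\vbp$, at least with randomization and a large additive term.

\paragraph{Our results.}
Our main theorem says that there is no such algorithm.

\begin{theorem}\label{thm:rand}
For every $d\ge1$, every randomized online algorithm $A$ for $\vbp$ has asymptotic competitive ratio at least $d/4$. That is, for every $\epsilon>0$ and every function $q(\cdot)$ there is an instance $W$ with
\[ \E[A(W)]\ \ge\ (d/4-\epsilon)\cdot\opt(W)+q(d). \]
\end{theorem}

The optimal ratio is thus $\Theta(d)$, with or without randomization and with or without an additive term. For deterministic algorithms we determine the leading constant as well. It is half that of First-Fit.

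\begin{theorem}\label{thm:det}
For every $d\ge1$, every deterministic online algorithm for $\vbp$ has asymptotic competitive ratio at least $(d+1)/2$. There is a deterministic online algorithm $A$ with $A(W)\le\big((d+1)/2+33\sqrt d\,\big)\cdot\opt(W)$ for all $W$.
\end{theorem}

The lower bound is also informative in small dimensions. For $d=8$, for example, it is $4.5$, whereas the bound in~\cite{BEL20} is $76/29$. The upper bound improves on First-Fit only for large $d$, and we have not optimized the constant $33$. Our methods also close the gap between the exponents $1/B$ and $1/(B-1)$.

\begin{theorem}\label{thm:small}
Let $d,B\ge1$ be integers. On $B$-small instances, every randomized online algorithm has asymptotic competitive ratio at least $d^{1/B}/9$, and there is a deterministic online algorithm $A$ with $A(W)\le 33\,d^{1/B}\cdot\opt(W)$.
\end{theorem}

We do not determine the leading constant for randomized algorithms on general instances. Theorems~\ref{thm:rand} and~\ref{thm:det} place it between $1/4$ and $1/2$.

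The idea behind Theorem~\ref{thm:rand} is to make each dimension carry much more information. In the coloring-based instances of~\cite{ACKS13,BC20,BCEL}, a dimension serves one vertex of a graph, or many identical copies of that vertex. We let two dimensions serve a clique of arbitrarily many \emph{distinguishable} vertices, and a later vertex may choose any interval of this clique as its non-neighbors. So $d$ dimensions encode about $d/2$ cliques, each of any size $N$. We construct a random graph of this kind that has an $N$-coloring, in which every color appears once in each clique. An online algorithm, however, can use a color three times only by guessing a random shift that it has not yet seen. It therefore needs about $dN/4$ colors.

Against a deterministic algorithm, an adaptive adversary can enforce two items per bin while spending only one dimension on each item, which gains a factor of $2$. Our algorithm shows that this is essentially the limit. Items with an entry above $1/2$ can be packed nearly two to a bin, and all other items can be packed with ratio $O(\sqrt d)$.

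\section{Preliminaries}\label{sec:prel}
This section fixes notation and recalls the earlier ideas on which we build. We write $[n]=\{1,\dots,n\}$, and $w(j)$ for the $j$-th coordinate of $w$. The \emph{asymptotic competitive ratio} of $A$ in dimension $d$ is the infimum of all $\alpha$ for which there is a number $q$ such that
\[ \E[A(W)]\le\alpha\cdot\opt(W)+q \qquad\text{for every instance } W. \]
Here $q$ may depend on anything except $W$, and $W$ is fixed before $A$ makes its random choices. A lower bound in dimension $d$ carries over to higher dimensions by padding with zeros.

\medskip
\noindent{\bf Reduction from coloring.}
The reduction in~\cite{ACKS13,BC20} gives each vertex $u$ a coordinate of its own, in which the item of $u$ has entry $1$. A later item has a tiny positive entry there if its vertex is adjacent to $u$, and entry $0$ otherwise. The sets that fit in a bin are then exactly the independent sets. For $B$-small instances one uses a coordinate for each set of $B$ vertices, which fill that coordinate together~\cite{ACKS13,LP23}.

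\medskip
\noindent{\bf Scales.}
We will leave a little room in such a coordinate, and use it to compare two numbers. Let $Z$ be a finite set of reals, $m\ge1$ an integer and $\eta>0$. For the $r$-th largest element $z$ of $Z$, put $\delta(z)=\eta\,(m+1)^{-r}$. We call $\delta$ the \emph{$(m,\eta)$-scale} on $Z$. The definition gives the following at once.

\begin{observation}\label{obs:scale}
For all $z\in Z$ we have $0<m\,\delta(z)<\eta$. If $z<z'$ are in $Z$, then $m\,\delta(z)<\delta(z')$.
\end{observation}

So an entry $1-m\,\delta(z)$ leaves room for $m$ entries $\delta(z')$ with $z'\le z$, but not for a single one with $z'>z$. Geometrically separated sizes are a standard device in bin packing lower bounds, see e.g.~\cite{BBDEL,BCEL}.

\medskip
\noindent{\bf Hidden colorings and adaptive inputs.}
The adversary of Halld\'orsson and Szegedy~\cite{HS94} maintains a coloring of its own, and fixes its color for a vertex only after the algorithm has colored that vertex. Section~\ref{sec:rand} follows this principle, with a different family of graphs. Section~\ref{sec:det} uses the adaptive method of~\cite{BBDEL,BCEL}. There, item sizes are generated by binary search, so that the way an item is packed decides whether it is larger or smaller than all later ones.

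\section{The asymptotic lower bound for randomized algorithms}\label{sec:rand}
Here we prove Theorem~\ref{thm:rand} and the lower bound in Theorem~\ref{thm:small}. We introduce window coloring in \S\ref{sec:window}, prove a lower bound for its online version in \S\ref{sec:window-lb}, and transfer that bound to $\vbp$ in \S\ref{sec:window-red}.

\subsection{The window coloring problem}\label{sec:window}
An \emph{$(m,N)$-window graph} has vertex set $[m]\times[N]$. Each \emph{layer} $V_j=\{j\}\times[N]$ is a clique. A vertex $v\in V_k$ has, for every $j<k$, a nonempty interval $I_j(v)\subseteq[N]$, called its \emph{window} in layer $j$. The windows specify the edges between layers:
\[ v \text{ is not adjacent to } (j,x) \quad\Longleftrightarrow\quad x\in I_j(v). \]

For an integer $B\ge1$, a coloring is \emph{$B$-relaxed} if every color class is independent or has at most $B$ vertices. A $1$-relaxed coloring is just a proper coloring, and this is the only case needed for Theorem~\ref{thm:rand}.

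In the online problem, $m$ and $N$ are known in advance. The vertices arrive layer by layer, in the order $(1,1),(1,2),\dots,(m,N)$. Each vertex reveals its windows on arrival and must be colored at that moment.

\subsection{Asymptotic lower bound for online window coloring}\label{sec:window-lb}
The point of the next theorem is that the chromatic number can be made arbitrarily large while the number of layers stays fixed.

\begin{theorem}\label{thm:window}
Let $m,B\ge1$ and $K\ge2$ be integers, and let $N=K^m$. There is a distribution over $(m,N)$-window graphs, all of chromatic number $N$, on which every online algorithm that produces a $B$-relaxed coloring uses at least
\[ \Big(1-\frac1K\Big)\frac{mN}{\max\{B,2\}} \]
colors in expectation.
\end{theorem}

We first describe the distribution. Identify $[N]$ with the strings $x=(x_1,\dots,x_m)\in\{0,\dots,K-1\}^m$ in lexicographic order, so that the strings with a given prefix form an interval. Arithmetic on digits is modulo $K$. Choose \emph{shifts} $s_1,\dots,s_m\in\{0,\dots,K-1\}$ independently and uniformly. The \emph{hidden color} of a vertex $(j,x)$ is the string
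\[ c(j,x)=(x_1,\dots,x_{j-1},\,x_j+s_j,\,x_{j+1},\dots,x_m). \]
For $v=(k,y)$ and $j<k$, define
\begin{equation}\label{eq:window}
I_j(v)=\{x:\ c(j,x)\text{ agrees with }y\text{ in the first }k-1\text{ digits}\}.
\end{equation}
This condition prescribes the first $k-1$ digits of $x$ and leaves the others free, so $I_j(v)$ is a nonempty interval. Note that the windows of all vertices in $V_1\cup\dots\cup V_k$ are determined by $s_1,\dots,s_{k-1}$.

\begin{observation}\label{obs:chi}
For every choice of the shifts, the graph has chromatic number $N$.
\end{observation}
\begin{proof}
A layer is a clique of size $N$, so it suffices to check that $c$ is a proper coloring. It is injective on each layer. Suppose $c(j,x)=c(k,y)$ with $j<k$. The string $c(k,y)$ agrees with $y$ in the first $k-1$ digits, and hence so does $c(j,x)$. By~\eqref{eq:window}, the two vertices are not adjacent.
\end{proof}

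The next observation is the heart of the argument. Two vertices have a common non-neighbor in a later layer only if the shift of the second vertex's layer takes one particular value.

\begin{observation}\label{obs:triple}
If $\{(i,x),(j,y),(k,z)\}$ is an independent set and $i<j<k$, then $s_j=x_j-y_j$.
\end{observation}
\begin{proof}
By~\eqref{eq:window}, both $c(i,x)$ and $c(j,y)$ agree with $z$ in the first $k-1$ digits, and so in digit $j$. This digit is $x_j$ in $c(i,x)$, and it is $y_j+s_j$ in $c(j,y)$.
\end{proof}

Now fix an online algorithm. Call a vertex $v=(j,y)$ \emph{lucky} if the first vertex to receive the color of $v$ is some $(i,x)$ with $i<j$ and $s_j=x_j-y_j$.

\begin{observation}\label{obs:lucky}
Every vertex is lucky with probability at most $1/K$.
\end{observation}
\begin{proof}
Let $v\in V_j$, and condition on $s_1,\dots,s_{j-1}$ and on the random bits of the algorithm. This fixes the input and the coloring up to the end of layer $j$, and in particular the first vertex with the color of $v$. The shift $s_j$ is still uniform, and at most one of its $K$ values makes $v$ lucky.
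\end{proof}

\begin{proofof}{Theorem~\ref{thm:window}}
A color class with more than $\max\{B,2\}$ vertices is independent, so its vertices lie in distinct layers. Apply Observation~\ref{obs:triple} to its first vertex, any intermediate vertex, and its last vertex. This shows that all intermediate vertices are lucky. Hence every color class, whatever its size, has at most $\max\{B,2\}$ vertices that are not lucky. By Observation~\ref{obs:lucky}, the expected number of vertices that are not lucky is at least $(1-1/K)mN$. The bound on the number of colors follows, and Observation~\ref{obs:chi} gives the chromatic number.
\end{proofof}

\subsection{The reduction to $\vbp$}\label{sec:window-red}
Membership in an interval amounts to two comparisons. Indeed, writing $\sigma I=\{\sigma x:x\in I\}$, we have for every nonempty interval $I\subseteq[N]$ and every $x\in[N]$ that
\begin{equation}\label{eq:two}
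x\in I\quad\Longleftrightarrow\quad \min(\sigma I)\le\sigma x\ \text{ for both }\sigma\in\{+1,-1\}.
\end{equation}
We spend one coordinate on each comparison. Two oppositely ordered coordinates are used in a similar spirit, to enforce an equality, in Woeginger's hardness proof for offline two-dimensional $\vbp$~\cite{Woe97}.

Let $m\ge B$ and $\eta=1/(B(B+1))$, and let $\delta$ be the $(m,\eta)$-scale on $\{-N,\dots,N\}$. The coordinates are the triples $(T,j,\sigma)$ with
\[ T\subseteq[m],\qquad |T|=B,\qquad j\in T,\qquad \sigma\in\{+1,-1\},\qquad (j,\sigma)\ne(m,-1). \]
There are at most $2B\binom mB-1$ of them. (For $B=1$ the set $T=\{j\}$ plays no role.) A vertex $v=(k,y)$ of an $(m,N)$-window graph becomes the item $w_v$ with
\[
w_v(T,j,\sigma)=
\begin{cases}
1/B-m\,\delta(\sigma y) & \text{if } k=j,\\
1/B & \text{if } k\in T\setminus\{j\},\\
\delta\big(\min(\sigma I_j(v))\big) & \text{if } k\notin T \text{ and } k>j,\\
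0 & \text{if } k\notin T \text{ and } k<j.
\end{cases}
\]
All entries lie in $[0,1/B]$, and $w_v$ can be computed as soon as $v$ arrives.

\begin{lemma}\label{lem:window-red}
Let $S$ be a set of vertices and $W_S=\{w_v:v\in S\}$. (i) If $S$ is independent, then $W_S$ fits in a bin. (ii) If $W_S$ fits in a bin and $|S|>B$, then $S$ is independent.
\end{lemma}
\begin{proof}
(i) The set $S$ has at most one vertex per layer. Fix a coordinate $(T,j,\sigma)$. By Observation~\ref{obs:scale}, the layers outside $T$ contribute less than $\eta$ in total. So if $S$ has no vertex in layer $j$, the sum is at most $(B-1)/B+\eta\le1$. Otherwise $S$ contains some $(j,x)$. Every $v\in S$ in a later layer has $x\in I_j(v)$, and thus $\min(\sigma I_j(v))\le\sigma x$. The layers outside $T$ then contribute at most $m\,\delta(\sigma x)$, and the layers in $T$ at most $1-m\,\delta(\sigma x)$.

(ii) Suppose first that two vertices of $S$ share a layer. Together with any $B-1$ other vertices of $S$, they occupy at most $B$ layers. Choose a set $T$ of size $B$ containing these layers, and any $j\in T$. In coordinate $(T,j,+1)$, each of the $B+1$ items has an entry larger than $1/B-\eta=1/(B+1)$, so they do not fit. Hence the vertices of $S$ lie in distinct layers.

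Next suppose that $S$ contains adjacent vertices $u=(j,x)$ and $v\in V_k$, with $j<k$. Then $x\notin I_j(v)$, so by~\eqref{eq:two} there is a $\sigma$ with $\sigma x<\min(\sigma I_j(v))$. Take $B-1$ further vertices of $S$, and let $T$ consist of their layers and $j$. Then $k\notin T$, and $(T,j,\sigma)$ is a coordinate because $j<m$. In this coordinate the $B+1$ items sum to
\[ 1-m\,\delta(\sigma x)+\delta\big(\min(\sigma I_j(v))\big), \]
which exceeds $1$ by Observation~\ref{obs:scale}. This is a contradiction.
\end{proof}

Apply the reduction to the random graph of Theorem~\ref{thm:window}. By part (i), every resulting instance has $\opt\le N$. By part (ii), the bins of any online packing algorithm $A$ form a $B$-relaxed coloring that is produced online. Averaging over the shifts gives the following. Whenever $m\ge B$ and $2B\binom mB-1\le d$, there is for every $K\ge2$ a fixed $B$-small instance $W$ in dimension $d$ with
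\begin{equation}\label{eq:main}
\opt(W)\le K^m\qquad\text{and}\qquad \E[A(W)]\ge\Big(1-\frac1K\Big)\frac{m}{\max\{B,2\}}\,K^m.
\end{equation}

\begin{proofof}{Theorem~\ref{thm:rand}}
We may assume $\epsilon<d/4$. Take $B=1$ and $m=\lceil d/2\rceil$, so that $2m-1\le d$. Choose $K\ge2$ so large that $d/(4K)\le\epsilon/2$ and $\epsilon K^m/2\ge q(d)$. Then~\eqref{eq:main} gives
\[ \E[A(W)]\ge(d/4-\epsilon/2)K^m\ge(d/4-\epsilon)\cdot\opt(W)+q(d). \qedhere \]
\end{proofof}

\begin{proofof}{the lower bound in Theorem~\ref{thm:small}}
Theorem~\ref{thm:rand} covers $B=1$, so let $B\ge2$ and put $\rho=d^{1/B}/(2e)$. If $\rho<1$, the claimed bound is below $1$ and holds trivially. Otherwise let $m=\lfloor\rho B\rfloor$. Then $m\ge B\ge2$, which also gives $m\ge\frac23\rho B$. The dimension suffices, since
\[ 2B\binom mB\le2^B\Big(\frac{em}{B}\Big)^B\le(2e\rho)^B=d. \]
Letting $K\to\infty$ in~\eqref{eq:main}, the asymptotic ratio is at least $m/B\ge d^{1/B}/(3e)\ge d^{1/B}/9$.
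\end{proofof}

\section{The asymptotic lower bound for deterministic algorithms}\label{sec:det}
We now prove the lower bound in Theorem~\ref{thm:det}, following the same three steps. The adversary will never let a color be used more than twice. The deterministic coloring adversary of~\cite{KYY26} has this property too, but it uses $n$ vertices and $\Theta(\log n)$ hidden colors, and so loses a logarithm in the usual reduction to $\vbp$. We use a different, recursive construction, in which almost every offline bin holds $d$ items.

\subsection{The level coloring problem}
In the \emph{level coloring problem} with $m$ types, a vertex $v$ has a \emph{type} in $[m]$ and a vector of \emph{levels} $\ell_v\in[0,1]^m$. A vertex $u$ of type $i$ and a vertex $v$ of type $j$ are \emph{compatible} if
\[ i\ne j,\qquad \ell_v(i)\le\ell_u(i),\qquad\text{and}\qquad \ell_u(j)\le\ell_v(j). \]
Every color class has to consist of pairwise compatible vertices, and $\chi$ denotes the least possible number of colors.

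The online problem is a game. The adversary presents a vertex, the algorithm colors it, and the next vertex may depend on the color classes formed so far. A deterministic strategy for the adversary is \emph{finite} if the number of vertices it presents is bounded over all plays. The algorithm has finitely many choices at each step, namely an existing class or a new one. So a finite strategy uses only finitely many different levels, over all plays together. We will use two immediate consequences of the definition of compatibility.

\begin{observation}\label{obs:levels}
(i) Applying one strictly increasing function to all levels does not change which pairs are compatible. In particular, any strategy can be played with all its levels inside any given subinterval of $[0,1]$ of positive length. (ii) If every level of $u$ is smaller than every level of $v$, then $u$ and $v$ are incompatible.
\end{observation}

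\subsection{Asymptotic lower bound for online level coloring}

\begin{theorem}\label{thm:level}
Fix $\epsilon\in(0,1]$. For every $m\ge1$ there is a constant $C_m\ge0$ with the following property. For every integer $N\ge0$, the adversary has a finite strategy $\mathcal S_m(N)$ with $m$ types such that, in every play, $\chi\le N$ and the algorithm uses at least $\big(\frac{m+1}2-\epsilon\big)N-C_m$ colors.
\end{theorem}

The proof is by induction on $m$. The main step is the next lemma, in which the bound on $\chi$ is allowed to depend on the play.

\begin{lemma}\label{lem:block}
Let $m\ge2$, suppose that Theorem~\ref{thm:level} holds for $m-1$ types, and let $n\ge mC_{m-1}/\epsilon$ be a positive integer. There is a finite strategy with $m$ types such that every play determines an integer $P\in[n,mn]$ for which $\chi\le P$ and the algorithm uses at least $\big(\frac{m+1}2-\epsilon\big)P$ colors.
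\end{lemma}

The strategy is given as Algorithm~\ref{alg:adv}. Its first part presents vertices of each type until $n$ of them have opened new colors. A vertex that joins an old color makes that color unusable. The offline coloring gives every such vertex a class of its own, and the second part fills these classes recursively with vertices of the other $m-1$ types.

\medskip
\begin{algorithm}[H]
\DontPrintSemicolon
$p_{\rm lo}\gets0$, $p_{\rm hi}\gets1$\;
\For(\tcp*[f]{first part}){$j\gets1$ \KwTo $m$}{
  \While{there are fewer than $n$ openers of type $j$}{
    $p\gets(p_{\rm lo}+p_{\rm hi})/2$\;
    present a vertex $v$ of type $j$ with $\ell_v(i)=0$ for $i<j$ and $\ell_v(i)=p$ for $i\ge j$\;
    call $p$ the \emph{pivot} of $v$\;
    \lIf{$v$ gets a new color}{call $v$ an \emph{opener} and set $p_{\rm lo}\gets p$}
    \lElse{call $v$ a \emph{joiner} and set $p_{\rm hi}\gets p$}
  }
}
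choose $\gamma>0$ smaller than the distance from any pivot to any other pivot and to $1$\;
\For(\tcp*[f]{second part}){$j\gets1$ \KwTo $m$}{
  $h_j\gets$ the number of joiners of type $j$\;
  \If{$h_j>0$}{
    let $p_j^-$ and $p_j^+$ be the smallest and largest pivot of a joiner of type $j$\;
    \emph{subgame $j$:} play $\mathcal S_{m-1}(h_j)$ on the types and coordinates $[m]\setminus\{j\}$, inside the interval $[p_j^+,p_j^++\gamma]$, and give each of its vertices level $p_j^-$ in coordinate $j$\;
  }
}
\caption{The adversary for Lemma~\ref{lem:block}}\label{alg:adv}
\end{algorithm}
\medskip

By the binary search, the pivot of an opener is smaller than all later pivots, and the pivot of a joiner is larger than all later pivots. In particular the pivots are distinct, and every opener has a smaller pivot than every joiner. Let $h=\sum_j h_j$.

\begin{observation}\label{obs:joiners}
We have $h\le(m-1)n$, and the strategy is finite.
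\end{observation}
\begin{proof}
Let $u$ be a joiner of type $j$, and let $v$ be a later vertex of the first part, of type $k\ge j$. Then $\ell_u(k)$ and $\ell_v(k)$ are the pivots of $u$ and $v$. So $\ell_u(k)>\ell_v(k)$, and the two vertices are incompatible. Hence no color has two joiners. The color of a joiner was first given to an opener of a smaller type, and there are never more than $(m-1)n$ openers of type smaller than $m$. This bounds $h$, and with it the length of the first part. The second part consists of at most $m$ finite strategies with parameters $h_j\le(m-1)n$.
\end{proof}

No vertex of subgame $j$ has type $j$. So coordinate $j$ does not affect compatibility within the subgame, and the guarantees of $\mathcal S_{m-1}(h_j)$ apply to it.

\begin{observation}\label{obs:offline}
We have $\chi\le n+h$.
\end{observation}
\begin{proof}
Let $u$ and $v$ be openers of types $i<j$. Then $\ell_v(i)=0\le\ell_u(i)$. Also $\ell_u(j)<\ell_v(j)$, as these levels are the two pivots. So openers of different types are compatible, and the $mn$ openers can be split into $n$ color classes.

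Next let $u$ be a joiner of type $j$, and let $v$ be a vertex of subgame $j$, of type $k\ne j$. Then $\ell_v(j)=p_j^-\le\ell_u(j)$ and $\ell_u(k)\le p_j^+\le\ell_v(k)$, so $u$ and $v$ are compatible. The vertices of subgame $j$ can be split into $h_j$ color classes, some possibly empty, and we add one joiner of type $j$ to each class.
\end{proof}

\begin{observation}\label{obs:online}
The algorithm uses at least $mn+\big(\frac m2-\epsilon\big)h-mC_{m-1}$ colors.
\end{observation}
\begin{proof}
All levels in subgame $j$ lie in $[p_j^-,p_j^++\gamma]$. These intervals are pairwise disjoint, because the pivots of the joiners decrease over time and so $p_k^++\gamma<p_j^-$ for $j<k$. They also lie above all levels of all openers. By Observation~\ref{obs:levels}(ii), no color is shared by two subgames, or by a subgame and an opener. The openers have $mn$ distinct colors, and subgame $j$ uses at least $(\frac m2-\epsilon)h_j-C_{m-1}$ colors.
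\end{proof}

\begin{proofof}{Lemma~\ref{lem:block}}
Let $P=n+h$. Observations~\ref{obs:joiners} and~\ref{obs:offline} give $n\le P\le mn$ and $\chi\le P$. Since $mC_{m-1}\le\epsilon n$, Observation~\ref{obs:online} shows that the number of colors is at least
\[ mn+\frac m2\,h-\epsilon P\ =\ \Big(\frac{m+1}2-\epsilon\Big)P+\frac{(m-1)n-h}{2}. \]
The last term is nonnegative by Observation~\ref{obs:joiners}.
\end{proofof}

\begin{proofof}{Theorem~\ref{thm:level}}
For $m=1$, present any $N$ vertices and take $C_1=0$. For $m\ge2$, fix $n$ as in Lemma~\ref{lem:block}, independently of $N$. Play the strategy of the lemma repeatedly, in pairwise disjoint subintervals of $[0,1]$. Start a new round whenever the values $P$ of the completed rounds sum to at most $N-mn$. There are at most $N/n$ rounds, and the final sum lies in $(N-mn,N]$. Hence $\chi\le N$. By Observation~\ref{obs:levels}(ii), different rounds use different colors, so the algorithm uses at least $(\frac{m+1}2-\epsilon)(N-mn)$ colors. We can therefore take $C_m=m^2n$.
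\end{proofof}

\subsection{The reduction to $\vbp$}
Take $m=d$. Let $Z$ be the finite set of all levels that $\mathcal S_d(N)$ can use, and let $\delta$ be the $(d,1/2)$-scale on $Z$. Both are fixed before the game starts. A vertex $v$ becomes the item $w_v\in[0,1]^d$ with
\[
w_v(j)=\begin{cases}1-d\,\delta(\ell_v(j)) & \text{if $v$ has type $j$},\\ \delta(\ell_v(j)) & \text{otherwise.}\end{cases}
\]

\begin{observation}\label{obs:level-red}
A set of these items fits in a bin if and only if the corresponding vertices are pairwise compatible.
\end{observation}
\begin{proof}
Two items of type $j$ both exceed $1/2$ in coordinate $j$. If $u$ has type $j$, $v$ has another type, and $\ell_v(j)>\ell_u(j)$, then $w_u(j)+w_v(j)>1$ by Observation~\ref{obs:scale}. So an incompatible pair never fits.

Conversely, a pairwise compatible set has at most one vertex of each type, and so at most $d$ vertices. If it has no vertex of type $j$, its sum in coordinate $j$ is below $1/2$. If it has a vertex $u$ of type $j$, then every other vertex contributes at most $\delta(\ell_u(j))$ to coordinate $j$, and the sum is at most $1$.
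\end{proof}

Let $A$ be a deterministic packing algorithm, and play $\mathcal S_d(N)$ against it, reading bins as colors. By Theorem~\ref{thm:level} and Observation~\ref{obs:level-red}, this produces an instance $W$ with $\opt(W)\le N$ and $A(W)\ge(\frac{d+1}2-\epsilon)N-C_d$. Letting $N\to\infty$ and then $\epsilon\to0$ proves the lower bound in Theorem~\ref{thm:det}.

\section{The upper bounds}
We give the algorithm of Theorem~\ref{thm:small} in \S\ref{sec:ub-small}. In \S\ref{sec:ub-gen} we use its case $B=2$ to complete the proof of Theorem~\ref{thm:det}.\footnote{For $B\ge2$, an $O(\sqrt d)$ bound for First-Fit is stated in the arXiv version of~\cite{LP23}, by analogy with the case of $\{0,1\}$-vectors proved there. We cannot use it, as it fails when entries may be tiny. For $j=1,\dots,d$, present two copies of the item with entry $1/2$ in coordinate $j$, entry $1/(2d)$ in all earlier coordinates, and $0$ elsewhere. First-Fit opens $d$ bins, while two bins suffice.}

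\subsection{Packing small items}\label{sec:ub-small}
We start with the case where a bound on the total load is known.

\begin{lemma}\label{lem:stage}
For every $L\ge1$ there is a deterministic online algorithm that uses at most $3e\,d^{1/B}L$ bins on every $B$-small instance whose items sum to at most $L$ in each coordinate.
\end{lemma}

The algorithm spreads the items over $M$ active bins using an exponential potential, a standard tool in online load balancing and packing~\cite{AAFPW97,ACKS13}. We make no attempt to prevent every overflow. A bin that would overflow is replaced, and the resulting drop in the potential pays for the replacement.

Let $a=e\,d^{1/B}$ and $M=\lceil(a-1)L\rceil$, so that $M\le aL$. Let $y_b$ be the load vector of the $b$-th active bin, and let $Y$ be the sum of all items seen so far, including those in closed bins. Define
\[ \Phi=\sum_{j=1}^d e^{B(1-Y(j)/L)}\sum_{b=1}^M a^{B\,y_b(j)}. \]

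\begin{algorithm}[H]
\DontPrintSemicolon
start with $M$ empty active bins and $Y=0$\;
\For{each arriving item $w$}{
  $Y\gets Y+w$\;
  choose $b\in[M]$ for which replacing $y_b$ by $y_b+w$ gives the smallest value of $\Phi$\;
  \eIf{$y_b+w$ is at most $1$ in every coordinate}{
    put $w$ in bin $b$, so that $y_b\gets y_b+w$\;
  }{
    declare an \emph{overflow}, put $w$ alone in a new bin, and close that bin\;
    close bin $b$ and replace it by an empty active bin, so that $y_b\gets0$\;
  }
}
\caption{Packing $B$-small items of total load at most $L$}\label{alg:small}
\end{algorithm}
\medskip

The packing is feasible by construction. Since $Y(j)\le L$, the weights $e^{B(1-Y(j)/L)}$ are always at least $1$.

\begin{observation}\label{obs:potential}
Processing an item never increases $\Phi$. If the item causes an overflow, then $\Phi$ decreases by at least $a^B-1$.
\end{observation}
\begin{proof}
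Suppose that $w$ were added to a uniformly random active bin, ignoring capacities. As $Bw(j)\in[0,1]$, convexity gives $a^{Bw(j)}-1\le(a-1)Bw(j)$. So in expectation, the inner sum for coordinate $j$ is multiplied by
\[ 1+\frac{a^{Bw(j)}-1}{M}\ \le\ 1+\frac{Bw(j)}{L}\ \le\ e^{Bw(j)/L}. \]
The update of $Y$ multiplies the weight of coordinate $j$ by $e^{-Bw(j)/L}$. Hence updating $Y$ and adding $w$ to the best bin $b$ does not increase $\Phi$.

In an overflow, this new load $y_b+w$ is then reset to $0$. Some coordinate of it exceeded $1$, so the corresponding term of the inner sum falls from more than $a^B$ to $1$. Its weight is at least $1$, and no other term increases.
\end{proof}

\begin{proofof}{Lemma~\ref{lem:stage}}
Initially $\Phi=de^BM=a^BM$, and at all times $\Phi\ge M$. By Observation~\ref{obs:potential} there are at most $M$ overflows. Each overflow closes two bins, so at most $3M\le3aL$ bins are used.
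\end{proofof}

\begin{proofof}{the upper bound in Theorem~\ref{thm:small}}
We guess $L$ by doubling. An item belongs to \emph{stage} $i$ if $i\ge0$ is the least integer such that this item and all earlier ones sum to at most $2^i$ in each coordinate. Pack stage $i$ in its own bins, using Algorithm~\ref{alg:small} with $L=2^i$. Let $r$ be the last stage of a nonempty instance $W$. Then $\opt(W)>2^{r-1}$, so $\sum_{i=0}^r2^i<4\,\opt(W)$. By Lemma~\ref{lem:stage}, the number of bins is at most $12e\,d^{1/B}\cdot\opt(W)\le33\,d^{1/B}\cdot\opt(W)$.
\end{proofof}

\subsection{Packing arbitrary items}\label{sec:ub-gen}
Call an item \emph{large} if it has an entry above $1/2$. We pack the large items by First-Fit, in bins reserved for them. The next bound uses a simple pairing argument, which appears for online coloring in~\cite{KYY26}.

\begin{observation}\label{obs:large}
First-Fit packs the large items of $W$ in at most $\frac{d+1}2\cdot\opt(W)$ bins.
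\end{observation}
\begin{proof}
In each coordinate, a bin has at most one item exceeding $1/2$. So the number $n$ of large items is at most $d\cdot\opt(W)$. Let $n_1$ be the number of First-Fit bins that end up with a single item. No two of these items fit together, since otherwise the later one would not have opened a bin. Hence $n_1\le\opt(W)$. The number of bins is at most $n_1+(n-n_1)/2=(n+n_1)/2$.
\end{proof}

The remaining items form a $2$-small instance, which the algorithm of Theorem~\ref{thm:small} packs in at most $33\sqrt d\cdot\opt(W)$ further bins. Adding the two bounds completes the proof of Theorem~\ref{thm:det}. All items in Section~\ref{sec:det} are large, so for instances consisting of large items, the optimal deterministic asymptotic ratio is exactly $(d+1)/2$.

\end{document}
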